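\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Which point processes are preserved by\\ branching Brownian motion in $\R^d$?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A point process is a fixed point of branching Brownian motion with a given drift if its law does not change under the dynamics. Fixed points have been classified on the real line. We classify them in every dimension and for every drift, assuming only that they are locally finite. The extremal ones correspond to the finite measures on an explicit spherical cap, whose rim carries critical modes of infinite intensity. This follows from a classification of all branching Brownian motions defined for every real time. We also determine all laws on the line that are stationary as seen from the rightmost particle, which gives a branching version of the theorem of Ruzmaikina and Aizenman. The main tool is a Feynman--Kac estimate for the ratio between a solution of the Fisher--KPP equation and a solution of its linearisation, which is uniform up to the critical speed.
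\end{abstract}

\section{Introduction}\label{sec:intro}

A population that reproduces without regulation may still look stationary to an observer who travels with its front. Branching Brownian motion (BBM) is the basic model in which this can be made precise. A point process is called a \emph{fixed point} with drift $-v$ if, after running BBM from it for any time $t$ and translating by $-vt$, one obtains a point process with the same law.

Without branching, the description of such equilibria is classical. Liggett~\cite{Lig} characterised the invariant measures of independent particle systems as mixtures of Poisson processes. Ruzmaikina and Aizenman~\cite{RA} studied independent particles on the line as seen from the leading one. Under a growth condition on the configuration, they showed that the stationary laws are mixtures of Poisson processes with exponential intensities. For critical branching, invariant measures were classified by Bramson, Cox and Greven~\cite{BCG}.

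For supercritical branching on the line, fixed points arise in the study of extremes~\cite{BD,ABBS,ABK}, and Kabluchko~\cite{Kab} studied the equilibria with exponential intensity. Chen, Garban and Shekhar~\cite{CGS1} classified the fixed points of BBM with critical drift that have a rightmost particle, and then described their domains of attraction~\cite{CGS2}. Recently, Chen, Chowdhury, Shekhar and Zhu~\cite{CCSZ} treated fixed points on the line that are only assumed to be locally finite.

In dimension $d\ge2$, much is known about a BBM started from one particle, including its extremal process~\cite{BKLMZ} and the anisotropy of its front~\cite{GMR}. The Fisher--KPP equation with compactly supported data is also well understood near the front~\cite{Gar,RRR}. To our knowledge, however, the fixed points have not been classified in any dimension $d\ge2$. A new feature is that a given drift can be compatible with a continuum of exponential profiles. Some of these are critical and the others accumulate on them, so the critical and supercritical cases cannot be treated separately. Moreover, the configurations need not have a leading particle in any direction.

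The main goal of this article is to solve this classification problem. We first classify all \emph{eternal} BBMs, that is, those defined for all $t\in\R$ (Theorem~\ref{thm:eternal}). We deduce the classification of fixed points for every dimension and drift (Theorem~\ref{thm:fixed}), and of the laws on the line that are stationary as seen from the tip (Theorem~\ref{thm:tip}). No growth or moment condition is imposed on the configurations. We believe Theorems~\ref{thm:eternal} and~\ref{thm:tip} to be new already for $d=1$. We claim no novelty for the case $d=1$ of Theorem~\ref{thm:fixed}.

Our method shares its starting point with the work of Madeira, Ortgiese and Penington~\cite{MOP} on the spatial Muller's ratchet, which builds on~\cite{Pen,Bra}. They regard the nonlinear term as a potential in a Feynman--Kac formula, and control the ratio of two population densities by writing both along the same Brownian path. We likewise treat the nonlinear term as a potential, and estimate the ratio between the Laplace functional of BBM and its mean density. The reduction of a fixed point problem to such asymptotics follows~\cite{Lig,CGS1}, and conditioning on the remote past is Dynkin's method~\cite{Dyn}. Entire solutions of the Fisher--KPP equation~\cite{HN,GWZ} pose a complementary problem, involving decay rates at most the critical one, whereas ours are at least the critical one. We do not use those results.

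\medskip
\noindent\textbf{Structure of the article.} Section~\ref{sec:model} contains the definitions and main results, and Section~\ref{sec:app} describes their consequences for different drifts. The proofs are outlined in Section~\ref{sec:overview}. Section~\ref{sec:pde} is devoted to the Fisher--KPP equation, Section~\ref{sec:class} to eternal processes and fixed points, and Section~\ref{sec:tip} to the process seen from the tip. Three Brownian estimates are proved in the appendix.

\medskip
\noindent\textbf{Notation.} Let $\cN$ be the space of locally finite counting measures on $\R^d$, with the vague topology. Sums and products over $\xi\in\cN$ count multiplicities, and $\xi+x$ is the translate of $\xi$ by $x$. For $g:\R^d\to[0,1]$, let $\Pi_g(\xi)=\prod_{x\in\xi}(1-g(x))$. We write
\[
p_t(y)=(2\pi t)^{-d/2}e^{-|y|^2/(2t)},\qquad \Phi(t,y)=e^{t/2}p_t(y),
\]
\[
\Lambda=\{\lambda\in\R^d:|\lambda|\ge1\},\qquad r(\lambda)=(|\lambda|-1)^+,\qquad \psi(\lambda)=\tfrac12(1+|\lambda|^2).
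\]
The positive constants $c$ and $C$ may change from line to line.

\section{Model definition and main results}\label{sec:model}

Fix $d\ge1$. Particles move as independent standard Brownian motions in $\R^d$. At rate $\beta$, each particle is replaced by a random number $L\in\{0,1,2,\dots\}$ of particles at its position. Let $X_t$ be the configuration at time $t$, and write $\E_\xi$ for the expectation when $X_0=\xi$. The following assumption is in force throughout.

\begin{assumption}[Branching mechanism]\label{ass}
We have $\E L>1$, $\E L^2<\infty$ and $\beta(\E L-1)=1/2$.
\end{assumption}

The last condition only fixes the scale, and makes the critical speed equal to $1$. For binary branching at rate $1$, all velocities and decay rates should be multiplied by $\sqrt2$.

For Borel $g:\R^d\to[0,1]$, let $u^g(t,y)=1-\E_{\delta_y}\Pi_g(X_t)$. By independence,
\begin{equation}\label{eq:mckean}
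\E_\xi\,\Pi_g(X_t)=\prod_{y\in\xi}\big(1-u^g(t,y)\big).
\end{equation}
By McKean's representation~\cite{McK}, $u^g$ is the $[0,1]$-valued solution with initial condition $g$ of the Fisher--KPP equation
\begin{equation}\label{eq:kpp}
\partial_tu=\tfrac12\Delta u+\big(\tfrac12-V(u)\big)u,\qquad V(w)=\tfrac12-\frac\beta w\big(1-w-\E(1-w)^L\big).
\end{equation}
Since $Lw-\binom L2w^2\le1-(1-w)^L\le Lw$, we have
\begin{equation}\label{eq:V}
0\le V(w)\le Cw\qquad\forall\,w\in[0,1].
\end{equation}
Let $\cG$ be the set of continuous $g:\R^d\to[0,1]$ such that $g\le A\Phi(a,\cdot)$ for some $A,a>0$. The parameter $a$ can always be increased, at the cost of changing $A$. Let $\cG_c$ consist of those $g\in\cG$ with compact support and $\max g<1$. The expectations of $\Pi_g$, $g\in\cG_c$, determine a law on $\cN$.

The building blocks of our classification are given by the following result.

\begin{proposition}\label{prop:asym}
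For every $g\in\cG$ there is a continuous function $\Gamma_g:\Lambda\to[0,\infty)$ such that, for all $b\in\R$ and $R>1$, as $t\to\infty$,
\begin{equation}\label{eq:asym}
\frac{u^g(t+b,-t\lambda)}{\Phi(t,t\lambda)}=r(\lambda)\Big(e^{b\psi(\lambda)}\Gamma_g(\lambda)+o(1)\Big)+O(t^{-3/4})
\end{equation}
uniformly in $|\lambda|\le R$. The first term on the right is read as $0$ if $|\lambda|\le1$.
\end{proposition}

For fixed $|\lambda|>1$, asymptotics of this type go back to Chauvin and Rouault~\cite{CR} in dimension one. What we need is the uniformity across the unit sphere.

\subsection{Eternal branching Brownian motions}

\begin{definition}
An \emph{eternal BBM} is an $\cN$-valued Markov process $(X_t)_{t\in\R}$ whose transitions are those of BBM. We let $\cF_t=\sigma(X_s:s\le t)$ and $\cF_{-\infty}=\bigcap_t\cF_t$.
\end{definition}

The marginals $(\pi_t)_{t\in\R}$ of an eternal BBM form an \emph{entrance law}: for $s<t$, a BBM started from $\pi_s$ is almost surely locally finite at time $t-s$ and has law $\pi_t$. By Kolmogorov's theorem, each entrance law defines an eternal BBM, unique in law.

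Let $\cM$ be the set of Borel measures $Z$ on $\Lambda$ with $\int e^{k\psi}\,dZ<\infty$ for every $k\in\mathbb N$, equipped with the weak topology. For $\xi\in\cN$ and $t>0$, define
\begin{equation}\label{eq:Zt}
Z_t(\xi)=\sum_{y\in\xi,\ |y|>t}r(y/t)\,\Phi(t,y)\,\delta_{-y/t}.
\end{equation}
Here $-y/t$ is the velocity needed to travel from $y$ to the origin in time $t$.

\begin{theorem}\label{thm:eternal}
The following statements hold.
\begin{enumerate}[(i)]
\item For each $Z\in\cM$ there is a unique law $\mathbf P^Z$ of an eternal BBM such that
\begin{equation}\label{eq:PZ}
\mathbf E^Z\,\Pi_g(X_t)=\exp\Big(-\int_\Lambda e^{t\psi(\lambda)}\Gamma_g(\lambda)\,Z(d\lambda)\Big)\qquad\forall\,t\in\R,\ g\in\cG.
\end{equation}
\item For every eternal BBM, the measures $Z_{2^n}(X_{-2^n})$ converge weakly, almost surely, to a random $Z\in\cM$. Conditionally on $\cF_{-\infty}$, the process has law $\mathbf P^Z$.
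\item Under $\mathbf P^Z$, the limit in (ii) is almost surely equal to $Z$.
\end{enumerate}
Consequently, $\mu\mapsto\int\mathbf P^Z\mu(dZ)$ is a bijection from the probability measures on $\cM$ onto the laws of eternal BBMs.
\end{theorem}

We write $\pi^Z$ for the law of $X_0$ under $\mathbf P^Z$. By~\eqref{eq:PZ}, superposing independent processes corresponds to adding their measures. In particular, each $\pi^Z$ is infinitely divisible.

\subsection{Fixed points}

For $v\in\R^d$, a law $\pi$ on $\cN$ is a \emph{fixed point with drift $-v$} if, when $X_0$ has law $\pi$, so does $X_t-vt$ for every $t\ge0$. Let
\[
\Sigma_v=\{\lambda\in\Lambda:\psi(\lambda)=\lambda\cdot v\}=\{\lambda:\ |\lambda|\ge1,\ |\lambda-v|^2=|v|^2-1\}.
\]

\begin{theorem}\label{thm:fixed}
A law $\pi$ on $\cN$ is a fixed point with drift $-v$ if and only if $\pi=\int\pi^Z\mu(dZ)$ for a probability measure $\mu$ on the set of finite measures on $\Sigma_v$. The measure $\mu$ is unique. In particular, the extremal fixed points are exactly the laws $\pi^Z$ with $Z$ a finite measure on $\Sigma_v$.
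\end{theorem}

\subsection{Stationarity as seen from the tip}

Let $d=1$, and let $\cN^{\rm top}$ be the set of non-empty $\xi\in\cN$ that are bounded above. For such $\xi$, put $\hat\xi=\xi-\max\xi$. A law $\hat\pi$ on $\{\xi\in\cN^{\rm top}:\max\xi=0\}$ is \emph{stationary from the tip} if, when $X_0$ has law $\hat\pi$, for each $t\ge0$ we have $X_t\in\cN^{\rm top}$ almost surely and $\hat X_t$ has law $\hat\pi$. We will see that $\pi^{\delta_\lambda}$ is carried by $\cN^{\rm top}$ for $\lambda\ge1$. Let $\hat\pi_\lambda$ be its image under $\xi\mapsto\hat\xi$.

\begin{theorem}\label{thm:tip}
Suppose that $d=1$ and $\Pb(L=0)=0$. A law $\hat\pi$ is stationary from the tip if and only if $\hat\pi=\int\hat\pi_\lambda\,\nu(d\lambda)$ for a probability measure $\nu$ on $[1,\infty)$. The measure $\nu$ is unique.
\end{theorem}

\section{Application to different drifts}\label{sec:app}

The next result, proved in Section~\ref{sec:proofs}, makes the modes more concrete.

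\begin{proposition}\label{prop:int}
For $g\in\cG_c$ and $|\lambda|>1$, with $B$ a standard Brownian motion,
\begin{equation}\label{eq:explicit}
r(\lambda)\Gamma_g(\lambda)=\int g(x)e^{-\lambda\cdot x}\,\E\exp\Big(-\int_0^\infty V\big(u^g(s,x-\lambda s+B_s)\big)ds\Big)dx.
\end{equation}
If $Z\in\cM$ does not charge the unit sphere, then $\pi^Z$ has intensity $x\mapsto\int e^{-\lambda\cdot x}r(\lambda)^{-1}Z(d\lambda)$. Otherwise the expected number of particles in the unit ball is infinite.
\end{proposition}

If $|v|<1$, then $\Sigma_v$ is empty, so the empty configuration is the only fixed point.

If $|v|=1$, then $\Sigma_v=\{v\}$. Translating the configuration by $x$ multiplies $Z$ by $e^{\lambda\cdot x}$, by Lemma~\ref{lem:gamma}(ii) below. Hence, in every dimension, a fixed point with critical drift is a mixture of the empty configuration and translates of the single process $\pi^{\delta_v}$. It is necessarily invariant in law under translations orthogonal to $v$.

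If $|v|>1$ and $d=1$, then $\Sigma_v$ is again a single point. If $|v|>1$ and $d\ge2$, then $\Sigma_v$ is the part outside the open unit ball of a sphere that meets the unit sphere orthogonally. The extremal fixed points now form an infinite-dimensional family. The rim $\{|\lambda|=1,\ \lambda\cdot v=1\}$ consists of critical modes. Thus, in contrast to the line, a supercritical drift admits extremal fixed points of infinite intensity.

\section{Overview of the proofs}\label{sec:overview}

By~\eqref{eq:mckean}, the conditional law of $X_0$ given $\cF_{-t}$ is encoded by $\prod_{y\in X_{-t}}(1-u^g(t,y))$. This is a backward martingale, so it converges as $t\to\infty$. To identify its limit we need to know $u^g(t,y)$ at the positions of all the particles of $X_{-t}$, about which we have assumed nothing.

On the analytic side, we study the ratio $u^g/\Phi$ in the variables $\sigma=1/t$ and $\lambda=-y/t$. The Feynman--Kac formula then involves a Brownian motion on a bounded time interval. Outside a thin layer around the unit sphere, the ratio is negligible inside the ball and the killing rate is bounded outside it. The ratio is therefore close to a solution of the heat equation in the exterior of the ball with Dirichlet boundary condition. The values of $\Gamma_g$ on the sphere arise as normal derivatives, which is why critical and supercritical modes fit together continuously.

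On the probabilistic side, the error in~\eqref{eq:asym} contributes $t^{-3/4}m_t$, where $m_t=\sum_{y\in X_{-t}}\Phi(t,y)$. We show that $m_t$ is at most of order $\sqrt t$. Particles well outside the sphere $|y|=t$ are controlled by the backward martingale. Particles well inside do not exist, since they would flood the origin. The remaining shell carries, in conditional mean, only a small fraction of $m_{2t}$, and we iterate this bound.

\section{Asymptotic behaviour of the Fisher--KPP equation}\label{sec:pde}

In this section we prove Proposition~\ref{prop:asym} and establish the properties of $\Gamma_g$ needed later.

\subsection{Feynman--Kac representation and lower bounds}

Treating $V(u^g)$ as a given bounded potential, the Feynman--Kac formula reads
\begin{equation}\label{eq:FK}
u^g(t,y)=\int g(x)\,\Phi(t,y-x)\,\E\exp\Big(-\int_0^tV\big(u^g(s,Y_s)\big)ds\Big)dx,
\end{equation}
where $Y$ is a Brownian bridge from $x$ to $y$ of duration $t$. In particular $u^g(t,\cdot)\le\Phi(t,\cdot)*g$, so
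\begin{equation}\label{eq:lin}
g\le A\Phi(a,\cdot)\quad\Longrightarrow\quad u^g(t,\cdot)\le A\Phi(t+a,\cdot).
\end{equation}
By its definition, $u^g$ is increasing in $g$ and continuous under pointwise convergence of $g$. Since $1-\Pi_g^2\le2(1-\Pi_g)$, we also have $u^{2g-g^2}\le2u^g$. We will often use the identity
\begin{equation}\label{eq:shift}
\frac{\Phi(t+b,t\lambda)}{\Phi(t,t\lambda)}=\Big(\frac t{t+b}\Big)^{d/2}\exp\Big(\frac b2+\frac{|\lambda|^2}2\cdot\frac{bt}{t+b}\Big).
\end{equation}
Fix a continuous $\chi$ with $\one_{B(0,1/2)}\le\chi\le\one_{B(0,1)}$, and put $g_0=\chi/2$ and $u_0=u^{g_0}$. The first lemma is a ballot estimate in the spirit of~\cite{Bra}.

\begin{lemma}\label{lem:lower}
There is $c>0$ such that, for $\ell\ge0$, $0<\eps\le e^{-\ell}$, $t\ge1$ and $|y|\ge t-\ell$,
\[
u^{\eps\chi}(t,y)\ge c\,\eps\min\Big\{1,\frac{(\ell+1)(|y|-t+\ell+1)}t\Big\}\Phi(t,y).
\]
\end{lemma}

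\begin{proof}
Let $\mathbf e$ be a unit vector with $y\cdot\mathbf e=|y|$. Since $\eps\chi(x)\le e^{1-\ell-x\cdot\mathbf e}$, we have $u^{\eps\chi}(s,x)\le e^{1-\ell+s-x\cdot\mathbf e}$. In~\eqref{eq:FK}, take $|x|\le1/2$ and set $z_s=Y_s\cdot\mathbf e-s+\ell+2$. By~\eqref{eq:V}, $V(u^{\eps\chi}(s,Y_s))\le Ce^{-z_s}$.

The process $z$ is a one-dimensional Brownian bridge with $z_0\ge\ell+1$ and $z_t\ge|y|-t+\ell+1$. Restrict to the event that it stays positive, and apply Lemma~\ref{lem:BM}(i) and Jensen's inequality. The expectation in~\eqref{eq:FK} is then at least $c\min\{1,z_0z_t/t\}$. Finally, by symmetry of the ball,
\[
\int_{B(0,1/2)}\Phi(t,y-x)\,dx=\Phi(t,y)\int_{B(0,1/2)}\cosh(x\cdot y/t)\,e^{-|x|^2/(2t)}dx\ge c\,\Phi(t,y).\qedhere
\]
\end{proof}

Let $A_0=16+4d$. Taking $\eps=e^{-\ell}/2$, with $\ell=0$ and with $\ell=A_0\log t$, we obtain for $t\ge1$
\begin{align}
u_0(t,y)&\ge c\min\{1,r(y/t)\}\,\Phi(t,y)&&\forall\,y\in\R^d,\label{eq:low1}\\
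u_0(t,y)&\ge c\,t^{-A_0-1}\,\Phi(t,y)&&\text{if }|y|\ge t-A_0\log t.\label{eq:low2}
\end{align}
We also need a crude form of the logarithmic delay of~\cite{Gar}.

\begin{lemma}\label{lem:inside}
There is $c_0\in(0,1)$ such that, for each $\eps\in(0,1]$ and all sufficiently large $t$, we have $u^{\eps\chi}(t,y)\ge c_0$ whenever $|y|\le t-A_0\log t$.
\end{lemma}

\begin{proof}
Write $u=u^{\eps\chi}$, and choose $c_0$ with $V\le1/4$ on $[0,c_0]$. Choose $R_0$ so that the principal Dirichlet eigenvalue of $-\frac12\Delta$ in $B(0,R_0)$ is $1/8$, and let $\phi$ be the eigenfunction with $\phi(0)=\max\phi=1$. For $\eta>0$, the function $\min\{c_0,\eta e^{\tau/8}\}\phi(\cdot-y)$ is a subsolution of~\eqref{eq:kpp} in $B(y,R_0)$. Hence
\[
u(s,\cdot)\ge\eta\text{ on }B(y,R_0)\quad\Longrightarrow\quad u(s+\tau,y)\ge\min\{c_0,\eta e^{\tau/8}\}\quad\forall\,\tau\ge0.
\]
If $|y|\ge R_0+1$, take $s=|y|-R_0$. On $B(y,R_0)$ we have $s\le|x|\le s+2R_0$, so $\Phi(s,x)\ge cs^{-d/2}$. Lemma~\ref{lem:lower} with $\ell=0$ allows us to take $\eta=c\eps t^{-1-d/2}$. Since $\tau=t-s\ge A_0\log t$, we get $\eta e^{\tau/8}\ge c\eps t$, which exceeds $c_0$ for large $t$. If $|y|<R_0+1$, take $s=1$ and use that $u(1,\cdot)$ is continuous and positive.
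\end{proof}

\subsection{Evolution of the ratio}

Let $w$ be a continuous $[0,1]$-valued solution of~\eqref{eq:kpp} on $[t_0,\infty)\times\R^d$, with $t_0\ge4$. Its \emph{ratio} is
\[
\rho(\sigma,\lambda)=\frac{w(1/\sigma,-\lambda/\sigma)}{\Phi(1/\sigma,\lambda/\sigma)},\qquad 0<\sigma\le1/t_0,
\]
where
\begin{equation}\label{eq:Phiinv}
\Phi(1/\sigma,\lambda/\sigma)=\Big(\frac\sigma{2\pi}\Big)^{d/2}\exp\Big(\frac{1-|\lambda|^2}{2\sigma}\Big).
\end{equation}
This is Appell's classical transformation. A direct computation gives
\[
\partial_\sigma\rho+\tfrac12\Delta\rho=U\rho,\qquad U(\sigma,\lambda)=\sigma^{-2}V\big(w(1/\sigma,-\lambda/\sigma)\big)\ge0.
\]
Let $W$ be a Brownian motion started from $\lambda$ at time $\sigma$. If $\rho$ is bounded, It\^o's formula shows that, for any stopping time $T$ with values in $[\sigma,1/t_0]$,
\begin{equation}\label{eq:FKinv}
\rho(\sigma,\lambda)=\E\Big[\rho(T,W_T)\exp\Big(-\int_\sigma^TU(\tau,W_\tau)\,d\tau\Big)\Big].
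\end{equation}
We will compare ratios with $h(\sigma,\lambda)=\min\{1,r(\lambda)+\sigma^{3/4}\}$, using the following barrier.

\begin{lemma}\label{lem:barrier}
On $\Omega=\{0<\sigma\le1/4,\ |\lambda|\ge1-\sigma^{3/4}\}$ there is a smooth function $H$ such that $ch\le H\le Ch$ and $\partial_\sigma H+\frac12\Delta H\le0$.
\end{lemma}

\begin{proof}
Let $x=|\lambda|-1+2\sigma^{3/4}$, $F(x)=\int_0^xe^{-\sqrt s}ds$ and $H=e^{-K_0\sigma^{1/4}}F(x)$, with $K_0=(6+4d)^3$. On $\Omega$ we have $r+\sigma^{3/4}\le x\le2(r+\sigma^{3/4})$, and $F(x)$ is comparable to $\min\{1,x\}$. This gives the bounds on $H$.

Next, $F\ge xF'$, $F''=-F'/(2\sqrt x)$, and $|\lambda|\ge1/2$ on $\Omega$. With $\zeta=x\sigma^{-1/2}$, it follows that
\begin{align*}
e^{K_0\sigma^{1/4}}\big(\partial_\sigma H+\tfrac12\Delta H\big)
&=-\tfrac14K_0\sigma^{-3/4}F+\Big(\tfrac32\sigma^{-1/4}+\frac{d-1}{2|\lambda|}\Big)F'+\tfrac12F''\\
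&\le\sigma^{-1/4}F'\Big(\tfrac32+d-\tfrac14\big(K_0\zeta+\zeta^{-1/2}\big)\Big).
\end{align*}
This is non-positive because $K_0\zeta+\zeta^{-1/2}\ge K_0^{1/3}$ for all $\zeta>0$.
\end{proof}

\begin{lemma}\label{lem:upper}
If $w\le A\Phi$ on $[t_0,\infty)\times\R^d$, then $\rho\le A'h$, where $A'$ depends on $w$ only through $A$ and $t_0$.
\end{lemma}

\begin{proof}
If $|\lambda|\le1-\sigma^{3/4}$, then $w\le1$ and~\eqref{eq:Phiinv} give
\[
\rho\le C\sigma^{-d/2}\exp(-\tfrac12\sigma^{-1/4})\le C\sigma^{3/4}.
\]
At $\sigma=1/t_0$ we have $\rho\le A\le At_0^{3/4}h$. For any other point, apply~\eqref{eq:FKinv} with $T$ the minimum of $1/t_0$ and the first time at which $|W_\tau|\le1-\tau^{3/4}$. At $(T,W_T)$ we have $\rho\le C_{A,t_0}H$, and $H(\tau,W_\tau)$ is a bounded supermartingale up to time $T$. Therefore $\rho(\sigma,\lambda)\le C_{A,t_0}H(\sigma,\lambda)$.
\end{proof}

Let $T_0$ be the hitting time of the closed unit ball by $W$. For $0\le\sigma\le\delta\le1/t_0$ with $\delta>0$, define
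\[
D_\delta(\sigma,\lambda)=\E\big[\rho(\delta,W_\delta);\,T_0>\delta\big].
\]
This function vanishes for $|\lambda|\le1$ and solves the backward heat equation for $|\lambda|>1$. The next lemma is the key estimate.

\begin{lemma}\label{lem:key}
Suppose that $\rho\le Ah$ on $(0,\delta]\times\R^d$. There is a constant $C_A$, independent of $w$ and $\delta$, such that
\[
|\rho(\sigma,\lambda)-D_\delta(\sigma,\lambda)|\le C_A\big(\sigma^{3/4}+\delta^{1/4}r(\lambda)\big)\qquad\forall\,\sigma\in(0,\delta),\ \lambda\in\R^d.
\]
\end{lemma}

\begin{proof}
By the supermartingale property of $H$, we have $D_\delta\le C_Ah$. This proves the claim when $|\lambda|\le1+\sigma^{3/4}$. By~\eqref{eq:Phiinv} and~\eqref{eq:V},
\begin{equation}\label{eq:outside}
w(1/\sigma,-\lambda/\sigma)\le Ae^{-\sigma^{-1/4}}\quad\text{and}\quad U(\sigma,\lambda)\le C_A\qquad\text{if }|\lambda|\ge1+\sigma^{3/4}.
\end{equation}
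Suppose that $|\lambda|>1+\sigma^{3/4}$, and let $T$ be the minimum of $\delta$ and the first time at which $|W_\tau|\le1+\tau^{3/4}$. By~\eqref{eq:FKinv} and~\eqref{eq:outside},
\[
0\le\E\rho(T,W_T)-\rho(\sigma,\lambda)\le(e^{C_A\delta}-1)\rho(\sigma,\lambda)\le C_A\delta\,(r(\lambda)+\sigma^{3/4}).
\]
Since $T\le T_0$, we also have $D_\delta(\sigma,\lambda)=\E D_\delta(T,W_T)$. The values $\rho(T,W_T)$ and $D_\delta(T,W_T)$ agree if $T=\delta$, and both lie in $[0,C_AT^{3/4}]$ if $T<\delta$. It remains to observe that, by Lemma~\ref{lem:BM}(ii),
\[
\E T^{3/4}\le\sigma^{3/4}+\int_0^\delta\tfrac34s^{-1/4}\,\Pb(T_0-\sigma>s)\,ds\le\sigma^{3/4}+3d\,r(\lambda)\,\delta^{1/4}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:asym}}

\begin{proof}[Proof of Proposition~\ref{prop:asym}]
Choose $a\ge4$ and $A$ with $g\le A\Phi(a,\cdot)$. Let $w(t,\cdot)=u^g(t-a,\cdot)$ for $t\ge a$, and let $\rho$ be its ratio. By~\eqref{eq:lin} and Lemma~\ref{lem:upper}, $\rho\le A'h$. Thus Lemma~\ref{lem:key} applies for all $\delta\le1/a$, with one constant.

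A bounded solution of the heat equation that vanishes on a smooth lateral boundary is smooth up to that boundary, with local bounds on its derivatives in terms of its supremum~\cite[Chapter~IV]{LSU}. Hence $D_\delta/r$ extends to a locally Lipschitz function on $[0,\delta/2]\times\Lambda$, with local Lipschitz constants depending only on $\delta$ and $A'$. Let $\gamma_\delta$ be its value at $\sigma=0$.

For $\delta'<\delta$, apply Lemma~\ref{lem:key} with $\delta$ and with $\delta'$, and let $\sigma\to0$. This gives $|\gamma_\delta-\gamma_{\delta'}|\le C\delta^{1/4}$ for $|\lambda|>1$, and so on $\Lambda$. There is therefore a continuous function $\gamma$ on $\Lambda$ with
\begin{equation}\label{eq:gamma}
|\gamma-\gamma_\delta|\le C\delta^{1/4}.
\end{equation}
Using Lemma~\ref{lem:key} again, we get for $|\lambda|>1$
\[
|\rho-r\gamma|\le C\sigma^{3/4}+r\big(C\delta^{1/4}+|D_\delta(\sigma,\cdot)/r-\gamma_\delta|\big),
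\]
while $\rho\le A'\sigma^{3/4}$ for $|\lambda|\le1$. Since $\delta$ is arbitrary, $\rho=r(\gamma+o(1))+O(\sigma^{3/4})$ as $\sigma\to0$, locally uniformly in $\lambda$. In particular $\gamma\le A'$.

Finally, with $t'=t+a+b$, we have $u^g(t+b,-t\lambda)=\Phi(t',t\lambda)\,\rho(1/t',t\lambda/t')$. For $|\lambda|\le R$ we have $t\lambda/t'=\lambda+O(1/t)$, and by~\eqref{eq:shift},
\[
\Phi(t',t\lambda)=e^{(a+b)\psi(\lambda)}\big(1+O(1/t)\big)\Phi(t,t\lambda).
\]
As $r$ is Lipschitz and $\gamma$ is uniformly continuous on bounded sets,~\eqref{eq:asym} follows with $\Gamma_g=e^{a\psi}\gamma$.
\end{proof}

\begin{lemma}\label{lem:gamma}
Let $g\in\cG$.
\begin{enumerate}[(i)]
\item If $g\le A\Phi(a,\cdot)$ with $a\ge4$, then $\Gamma_g\le C_{A,a}e^{a\psi}$. Moreover, $\Gamma_{g_0}>0$ on $\Lambda$.
\item For $s\ge0$ and $x\in\R^d$, we have $\Gamma_{u^g(s,\cdot)}=e^{s\psi}\Gamma_g$ and $\Gamma_{g(\cdot-x)}(\lambda)=e^{-\lambda\cdot x}\Gamma_g(\lambda)$.
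\item If $g_n\to g$ pointwise and all $g_n\in\cG$ are bounded by the same function $A\Phi(a,\cdot)$, then $\Gamma_{g_n}\to\Gamma_g$ pointwise on $\Lambda$.
\item Let $g^{(s)}=1-(1-u^g(s,\cdot))^2$. Then $e^{-s\psi}\Gamma_{g^{(s)}}\le2\Gamma_g$, and $e^{-s\psi}\Gamma_{g^{(s)}}\to2\Gamma_g$ pointwise on $\Lambda$ as $s\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We keep the notation of the previous proof. The upper bound in (i) was obtained there. By~\eqref{eq:low1}, $\Gamma_{g_0}\ge c\min\{1,1/r\}$ for $|\lambda|>1$, and positivity on the sphere follows by continuity. For $|\lambda|>1$, (ii) follows from~\eqref{eq:asym} and the limit $\Phi(t,t\lambda+x)/\Phi(t,t\lambda)\to e^{-\lambda\cdot x}$. It extends to the sphere by continuity.

For (iii), the ratios at time $\delta$ converge pointwise and boundedly. So the corresponding functions $\gamma_\delta$ converge for $|\lambda|>1$, and then on $\Lambda$ by the uniform Lipschitz bounds. The constant in~\eqref{eq:gamma} does not depend on $n$, and (iii) follows.

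For (iv), let $\delta=1/(a+s)$ and $\tilde w(t,\cdot)=u^{g^{(s)}}(t-a-s,\cdot)$ for $t\ge1/\delta$. Then $\tilde w\le2w$, which gives the stated inequality. It also shows that the ratio $\tilde\rho$ of $\tilde w$ is at most $2A'h$. Let $\tilde\gamma=e^{-(a+s)\psi}\Gamma_{g^{(s)}}$, which is the limit of $\tilde\rho/r$ as $\sigma\to0$ when $|\lambda|>1$. By Lemma~\ref{lem:key},
\[
|\tilde\gamma-\tilde D_\delta(0,\cdot)/r|\le C\delta^{1/4},
\]
where $\tilde D_\delta$ is defined from $\tilde\rho$ and $C$ does not depend on $s$. At time $\delta$ we have $2\rho-\tilde\rho=w\rho\le C\delta^{3/4}$. Indeed, $\rho\le2A'\delta^{3/4}$ if $|\lambda|\le1+\delta^{3/4}$, and otherwise we use~\eqref{eq:outside}. By Lemma~\ref{lem:BM}(ii), it follows that $|2D_\delta-\tilde D_\delta|(0,\lambda)\le C\delta^{1/4}r(\lambda)$. Together with~\eqref{eq:gamma}, this yields $|\tilde\gamma-2\gamma|\le C\delta^{1/4}$, and (iv) follows.
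\end{proof}

\section{Classification of eternal processes and fixed points}\label{sec:class}

\subsection{Limits of products}

For $\xi\in\cN$, let $m_t(\xi)=\sum_{y\in\xi}\Phi(t,y)$. We call a sequence $(t_n,\xi_n)$ with $t_n\to\infty$ \emph{admissible} if
\begin{equation}\label{eq:adm}
t_n^{-3/4}m_{t_n}(\xi_n)\to0\qquad\text{and}\qquad\limsup_{n\to\infty}\int e^{k\psi}\,dZ_{t_n}(\xi_n)<\infty\quad\forall\,k\in\mathbb N.
\end{equation}

\begin{lemma}\label{lem:product}
If $(t_n,\xi_n)$ is admissible and $Z_{t_n}(\xi_n)\to Z$ weakly, then $Z\in\cM$, and for all $g\in\cG$ and $b\in\R$,
\[
\prod_{y\in\xi_n}\big(1-u^g(t_n+b,y)\big)\to\exp\Big(-\int e^{b\psi}\Gamma_g\,dZ\Big).
\]
\end{lemma}

\begin{proof}
Fatou's lemma gives $Z\in\cM$. Write $t=t_n$, and choose $a\ge\max\{4,-b\}$ and $A$ with $g\le A\Phi(a,\cdot)$. By~\eqref{eq:lin} and~\eqref{eq:shift}, for $R\ge2$,
\[
\sum_{y\in\xi_n,\ |y|>Rt}u^g(t+b,y)\le A\int_{|\lambda|>R}e^{(a+b)\psi}\,dZ_t(\xi_n).
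\]
By~\eqref{eq:adm}, this tends to $0$ as $R\to\infty$, uniformly in large $n$. By Lemma~\ref{lem:gamma}(i), so does the integral of $e^{b\psi}\Gamma_g$ against $Z_t(\xi_n)$ over $\{|\lambda|>R\}$. Summing~\eqref{eq:asym} over the other particles gives
\[
\sum_{y\in\xi_n,\ |y|\le Rt}u^g(t+b,y)=\int_{|\lambda|\le R}\big(e^{b\psi}\Gamma_g+o(1)\big)\,dZ_t(\xi_n)+O\big(t^{-3/4}m_t(\xi_n)\big).
\]
Hence $\sum_{y\in\xi_n}u^g(t+b,y)\to\int e^{b\psi}\Gamma_g\,dZ$.

It remains to check that the largest term of this sum tends to $0$. If $y\in\xi_n$ and $|y|\le t+t^{1/4}$, then $u^g(t+b,y)\le Ct^{-3/4}m_t(\xi_n)$ by~\eqref{eq:asym}. If $|y|>t+t^{1/4}$, then $u^g(t+b,y)\le Ae^{a+b-t^{1/4}}$, by~\eqref{eq:lin} and the bound $\Phi(s,y)\le e^{s-|y|}$ for $s\ge1$.
\end{proof}

\subsection{Control of the remote past}

\begin{lemma}\label{lem:past}
For every eternal BBM, the sequence $(2^n,X_{-2^n})$ is almost surely admissible.
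\end{lemma}

\begin{proof}
Throughout the proof, $t$ and $s$ range over the powers of $2$. Let $g\in\cG_c$ and $b\in\R$. By~\eqref{eq:mckean} and backward martingale convergence, almost surely
\begin{equation}\label{eq:mart}
\prod_{y\in X_{-t}}\big(1-u^g(t+b,y)\big)=\E\big[\Pi_g(X_b)\,\big|\,\cF_{-t}\big]\longrightarrow M(g,b):=\E\big[\Pi_g(X_b)\,\big|\,\cF_{-\infty}\big].
\end{equation}
Since $X_b$ is locally finite, $M(g,b)>0$ almost surely. Therefore
\begin{equation}\label{eq:sum}
\limsup_{t\to\infty}\sum_{y\in X_{-t}}u^g(t+b,y)<\infty\quad\text{almost surely.}
\end{equation}

\medskip\noindent\underline{Step 1: moments of $Z_t$.} Fix $k$, let $b=2k+2$, and write $\lambda=-y/t$. If $t\ge b$ and $|\lambda|\ge4$, then $|y|\ge2(t+b)$. In this case~\eqref{eq:low1} and~\eqref{eq:shift} give
\[
u_0(t+b,y)\ge c\,\Phi(t+b,y)\ge c\,e^{(k+1)\psi(\lambda)}\Phi(t,y)\ge c\,e^{k\psi(\lambda)}r(\lambda)\Phi(t,y).
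\]
If $|\lambda|<4$, then $e^{k\psi(\lambda)}r(\lambda)\Phi(t,y)\le C_ku_0(t,y)$ by~\eqref{eq:low1}. So~\eqref{eq:sum} implies the second condition in~\eqref{eq:adm}.

\medskip\noindent\underline{Step 2: there are no particles well inside the sphere.} As $j\to\infty$, $M(\chi/j,0)\uparrow1$ almost surely. So almost surely there is $j$ such that the product in~\eqref{eq:mart}, with $g=\chi/j$ and $b=0$, exceeds $1-c_0$ for all large $t$. Then so does each of its factors. By Lemma~\ref{lem:inside}, for all large $t$, every $y\in X_{-t}$ satisfies $|y|>t-A_0\log t$.

\medskip\noindent\underline{Step 3: the bound on $m_t=m_t(X_{-t})$.} For $K\in\mathbb N$, let $E_t^K$ be the event that, for all $s\ge t$,
\[
\sum_{y\in X_{-s}}u_0(s,y)\le K\qquad\text{and}\qquad|y|>s-A_0\log s\quad\forall\,y\in X_{-s}.
\]
Then $E_t^K\in\cF_{-t}$ and $E_t^K\subset E_{2t}^K$. By~\eqref{eq:sum} and Step~2, the union of these events over $t$ and $K$ has probability one. Put $\alpha(t)=\E[m_t;E_t^K]$. By~\eqref{eq:low2},
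\begin{equation}\label{eq:poly}
\alpha(t)\le CKt^{A_0+1}.
\end{equation}
Let $\eta=2^{-A_0-2}/(3d)$, and take $t$ so large that $A_0\log t\le\eta\sqrt t$. Let $S_t=\{y:\big||y|-t\big|\le\eta\sqrt t\}$, and let $m_t'$ be the part of $m_t$ coming from particles in $S_t$. On $E_t^K$, all other particles satisfy $r(y/t)>\eta/\sqrt t$. Hence, by~\eqref{eq:low1},
\[
m_t\le m_t'+CK\sqrt t\qquad\text{on }E_t^K.
\]
The mean density at time $t$ of the descendants of a particle at $y'$ is $\Phi(t,\cdot-y')$, and
\[
\Phi(t,y-y')\,\Phi(t,y)=\Phi(2t,y')\,p_{t/2}(y-y'/2).
\]
Therefore, by Lemma~\ref{lem:BM}(iii),
\[
\E[m_t'\,|\,\cF_{-2t}]=\sum_{y'\in X_{-2t}}\Phi(2t,y')\int_{S_t}p_{t/2}(y-y'/2)\,dy\le3d\eta\,m_{2t}.
\]
Since $E_t^K\subset E_{2t}^K\in\cF_{-2t}$, we obtain, for all large $t$,
\[
\alpha(t)\le CK\sqrt t+2^{-A_0-2}\alpha(2t).
\]
We iterate this inequality. By~\eqref{eq:poly} the remainder $2^{-j(A_0+2)}\alpha(2^jt)$ tends to $0$, so $\alpha(t)\le CK\sqrt t$. Thus $\sum_tt^{-3/4}\alpha(t)<\infty$, and $t^{-3/4}m_t\to0$ almost surely on $\bigcup_tE_t^K$. Taking the union over $K$ completes the proof.
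\end{proof}

\subsection{Proofs of the classification results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:eternal}]
(i) Let $Z\in\cM$. Restrict $Z$ to $\{|\lambda|\le n\}$, and move each point by at most $1/n$ into a finite subset of $\{|\lambda|>1\}$. This gives measures $Z^{(n)}=\sum_jw_j\delta_{\lambda_j}$ that converge weakly to $Z$, with $\sup_n\int e^{k\psi}dZ^{(n)}<\infty$ for each $k$. Let $\xi_n$ have
\[
\Big\lfloor\frac{w_j}{r(\lambda_j)\Phi(t_n,t_n\lambda_j)}\Big\rfloor\quad\text{particles at }-t_n\lambda_j\text{ for each }j.
\]
Then $Z_{t_n}(\xi_n)\le Z^{(n)}$ and $m_{t_n}(\xi_n)\le\sum_jw_j/r(\lambda_j)$. Also $\Phi(t,t\lambda_j)\to0$ as $t\to\infty$. So if $t_n$ grows fast enough, $(t_n,\xi_n)$ is admissible and $Z_{t_n}(\xi_n)\to Z$.

Start a BBM $X^{(n)}$ from $\xi_n$ at time $-t_n$. By~\eqref{eq:mckean} and Lemma~\ref{lem:product}, $\E\Pi_g(X_t^{(n)})$ converges to the right-hand side of~\eqref{eq:PZ}. Take $g=1-e^{-\eps\varphi}$, with $\varphi\ge0$ continuous and compactly supported. By Lemma~\ref{lem:gamma}(i) and~(iii), the limit tends to $1$ as $\eps\to0$. So $\sum_{x\in X_t^{(n)}}\varphi(x)$ is tight for each such $\varphi$, which means that $(X_t^{(n)})_n$ is tight in $\cN$~\cite[Chapter~4]{Kal}. Its limit law $\pi_t$ satisfies~\eqref{eq:PZ} for $g\in\cG_c$. The identity extends to $g\in\cG$ by increasing approximation and Lemma~\ref{lem:gamma}(i) and~(iii).

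Now start a BBM from $\pi_t$. By~\eqref{eq:mckean} and Lemma~\ref{lem:gamma}(ii), after time $s$ the expectation of $\Pi_g$ equals
\[
\int\Pi_{u^g(s,\cdot)}\,d\pi_t=\exp\Big(-\int e^{(t+s)\psi}\Gamma_g\,dZ\Big)=\int\Pi_g\,d\pi_{t+s}.
\]
Taking $g=1-e^{-\eps\varphi}$ and $\eps\to0$ shows that the configuration is locally finite. It therefore has law $\pi_{t+s}$, and $(\pi_t)$ is an entrance law. This proves (i).

\medskip
(ii) By Lemma~\ref{lem:past}, almost surely every subsequence of $Z_{2^n}(X_{-2^n})$ has a further subsequence that converges weakly. By Lemma~\ref{lem:product},~\eqref{eq:mart} and Lemma~\ref{lem:gamma}(ii), any limit $Z$ belongs to $\cM$ and satisfies
\begin{equation}\label{eq:laplace}
\int e^{-\lambda\cdot x}\,\Gamma_{g_0}(\lambda)\,Z(d\lambda)=-\log M\big(g_0(\cdot-x),0\big)\qquad\forall\,x\in\mathbb Q^d.
\end{equation}
Since $\Gamma_{g_0}>0$, uniqueness of Laplace transforms shows that~\eqref{eq:laplace} determines $Z$. So the whole sequence converges, and $Z$ is $\cF_{-\infty}$-measurable. Using Lemma~\ref{lem:product} and~\eqref{eq:mart} once more,
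\[
\E\big[\Pi_g(X_b)\,\big|\,\cF_{-\infty}\big]=\exp\Big(-\int e^{b\psi}\Gamma_g\,dZ\Big)\qquad\forall\,g\in\cG_c,\ b\in\R.
\]
This identifies the conditional law of each $X_b$. The Markov property then identifies all conditional finite-dimensional distributions.

\medskip
(iii) Work under $\mathbf P^Z$, and let $g\in\cG_c$ and $M_s=\mathbf E^Z[\Pi_g(X_0)\,|\,\cF_{-s}]$. By~\eqref{eq:mckean}, $M_s^2=\Pi_{g^{(s)}}(X_{-s})$. By~\eqref{eq:PZ}, Lemma~\ref{lem:gamma}(iv) and dominated convergence, as $s\to\infty$,
\[
\mathbf E^ZM_s^2=\exp\Big(-\int e^{-s\psi}\Gamma_{g^{(s)}}\,dZ\Big)\longrightarrow\exp\Big(-2\int\Gamma_g\,dZ\Big)=\big(\mathbf E^Z\,\Pi_g(X_0)\big)^2.
\]
So $M(g,0)$ has variance zero, and equals $\exp(-\int\Gamma_g\,dZ)$ almost surely. By~\eqref{eq:laplace}, the limit in (ii) is $Z$.

Finally, mixtures of eternal BBMs are eternal BBMs. The map $\mu\mapsto\int\mathbf P^Z\mu(dZ)$ is onto by~(ii), and by~(iii) $\mu$ is the law of the limit in~(ii).
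\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $\theta(\lambda)=\psi(\lambda)-\lambda\cdot v$. By~\eqref{eq:PZ} and Lemma~\ref{lem:gamma}(ii), if $X$ has law $\mathbf P^Z$, then $(X_{t+s}-vs)_{t\in\R}$ has law $\mathbf P^{e^{s\theta}Z}$. If $Z$ is carried by $\Sigma_v$, then $e^{s\theta}Z=Z$. So $\pi^Z$ is a fixed point, and so is any mixture of such laws. Every finite measure on $\Sigma_v$ belongs to $\cM$, because $\Sigma_v$ is compact.

Conversely, let $\pi$ be a fixed point. The translates of $\pi$ by $vt$, $t\in\R$, form an entrance law. Let $X$ be the associated eternal BBM, and let $Z$ be its random measure. For each $s$, the process $(X_{t+s}-vs)_{t\in\R}$ has the same law as $X$. By the uniqueness in Theorem~\ref{thm:eternal}, $e^{s\theta}Z$ has the same law as $Z$. Thus $Z(\{\theta>0\})$ has the law of $\int_{\{\theta>0\}}e^{s\theta}dZ$, which tends to $0$ almost surely as $s\to-\infty$. Hence $Z(\{\theta>0\})=0$ almost surely. Letting $s\to+\infty$ gives $Z(\{\theta<0\})=0$ in the same way, so $Z$ is carried by $\Sigma_v$.

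The law $\pi$ determines the entrance law, and hence $\mu$. The map $\mu\mapsto\pi$ is therefore an affine bijection, which identifies the extreme points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:int}]
Take $y=-t\lambda$ in~\eqref{eq:FK}, and realise the bridge as
\[
Y_s=x-\lambda s+B_s-\frac st(B_t+x).
\]
For fixed $s$, $Y_s\to x-\lambda s+B_s$ as $t\to\infty$, and $\Phi(t,y-x)/\Phi(t,y)\to e^{-\lambda\cdot x}$. Moreover, $u^g(s,Y_s)\le\min\{1,Ce^{G}\}$ with $G=s+Y_s\cdot\lambda/|\lambda|$. For $x$ in the support of $g$, the variable $G$ is Gaussian with mean at most $C-r(\lambda)s$ and variance at most $s$. So $\E V(u^g(s,Y_s))\le Ce^{-cs}$ uniformly in $t\ge s$, and~\eqref{eq:explicit} follows.

Next, $\mathbf E^Z\sum_{x\in X_0}g(x)=\lim_{\eps\to0}\eps^{-1}\int\Gamma_{\eps g}\,dZ$. For $|\lambda|>1$, by~\eqref{eq:explicit} and dominated convergence, $\eps^{-1}\Gamma_{\eps g}(\lambda)$ converges to $r(\lambda)^{-1}\int g(x)e^{-\lambda\cdot x}dx$ and is bounded by this limit. Fatou's lemma gives the formula for the intensity. For $|\lambda|=1$, Lemma~\ref{lem:lower} with $\ell=\log(1/\eps)$ and continuity give $\Gamma_{\eps\chi}(\lambda)\ge c\eps\log(1/\eps)$. This proves the last claim.
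\end{proof}

\section{The process seen from the tip}\label{sec:tip}

In this section we prove Theorem~\ref{thm:tip}, so we suppose that $d=1$ and $\Pb(L=0)=0$. The plan is to embed a law that is stationary from the tip into an eternal BBM. This requires a centring that is known in advance, and we construct it first.

Let $q(t,x)=\Pb_{\delta_0}(\max X_t>x)$, which solves~\eqref{eq:kpp} with initial condition $\one_{(-\infty,0)}$. Let $\omega$ be the decreasing travelling wave of speed $1$ from $1$ to $0$, normalised by $\omega(0)=1/2$. We use two classical facts~\cite{KPP,Bra}. First, $\omega(w)$ is comparable to $(1+w)e^{-w}$ for $w\ge0$. Second, $q$ is steeper than $\omega$: if $t>0$ and $q(t,x)=\omega(w)$, then
\begin{equation}\label{eq:steep}
q(t,x+k)\le\omega(w+k)\quad\text{and}\quad q(t,x-k)\ge\omega(w-k)\qquad\forall\,k\ge0.
\end{equation}
Suppose that $\xi\in\cN^{\rm top}$, $t>0$ and
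\begin{equation}\label{eq:finite}
\sum_{y\in\xi}q(t,x-y)<\infty\qquad\forall\,x\in\R.
\end{equation}
This sum is continuous and strictly decreasing in $x$, so it equals $1/2$ at a unique point $x=\mathsf c_t(\xi)$. Clearly $\mathsf c_t(\xi+x)=\mathsf c_t(\xi)+x$.

\begin{lemma}\label{lem:tight}
The laws of $\max X_t-\mathsf c_t(\xi)$ under $\Pb_\xi$ form a tight family, as $(t,\xi)$ ranges over all pairs satisfying~\eqref{eq:finite}.
\end{lemma}

\begin{proof}
Write $\mathsf c=\mathsf c_t(\xi)$ and $q(t,\mathsf c-y)=\omega(w_y)$. Then $\sum_y\omega(w_y)=1/2$, so $w_y\ge0$ for all $y\in\xi$. By~\eqref{eq:steep},
\[
\Pb_\xi(\max X_t>\mathsf c+k)\le\sum_y\omega(w_y+k)\le C(1+k)e^{-k},
\]
and $\Pb_\xi(\max X_t\le\mathsf c-k)\le\prod_y(1-\omega(w_y-k))$. If some $w_y\le k/2$, this product is at most $1-\omega(-k/2)$. Otherwise, for every $y$,
\[
\omega(w_y-k)\ge\omega(w_y-k/2)\ge\frac{c\,e^{k/2}}{1+k}\,\omega(w_y),
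\]
and the product is at most $\exp(-ce^{k/2}/(1+k))$. Both bounds tend to $0$ as $k\to\infty$.
\end{proof}

\begin{lemma}\label{lem:embed}
If $\hat\pi$ is stationary from the tip, there is an eternal BBM such that, for each $t\in\R$, $X_t\in\cN^{\rm top}$ almost surely and $\hat X_t$ has law $\hat\pi$.
\end{lemma}

\begin{proof}
Let $X'$ be a BBM started from $\hat\pi$. By stationarity, the laws of $(X'_{t+n}-\max X'_n)_{t\ge-n}$ are consistent in $n$. They define a process $(\Xi_t)_{t\in\R}$ with $\max\Xi_0=0$ such that, for each $s$, $(\Xi_{s+t}-\max\Xi_s)_{t\ge0}$ is a BBM started from $\hat\pi$. Since $X'_t$ has finitely many particles above any level, the second Borel--Cantelli lemma shows that~\eqref{eq:finite} holds for $\hat\pi$-almost every $\xi$.

Let $\eta_n=-\mathsf c_n(\Xi_{-n})$. Then $(\Xi_t+\eta_n)_{t\ge-n}$ is a BBM translated by a function of its initial state, so it is again a BBM. In particular, for $-n\le s<t$ and $g\in\cG_c$,
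\begin{equation}\label{eq:pre}
\E\,\Pi_g(\Xi_t+\eta_n)=\E\,\Pi_{u^g(t-s,\cdot)}(\Xi_s+\eta_n).
\end{equation}
Since $\eta_n=\max(\Xi_0+\eta_n)$, the sequence $(\eta_n)$ is tight by Lemma~\ref{lem:tight}. A tight sequence has a stably convergent subsequence~\cite[Chapter~3]{HL}. That is, on an extension of the probability space there is $\eta$ such that, along a subsequence, $\E G(\Xi,\eta_n)\to\E G(\Xi,\eta)$ for all bounded measurable $G$ that are continuous in the second variable.

Both integrands in~\eqref{eq:pre} are almost surely continuous in $\eta_n$. For the second one, note that for $\eta$ in a bounded set we have $u^g(t-s,y+\eta)\le q(t-s,x-y)$ for a suitable $x$, and use~\eqref{eq:finite}. So~\eqref{eq:pre} holds with $\eta$ in place of $\eta_n$, for all $s<t$. As in the proof of Theorem~\ref{thm:eternal}(i), the laws of $\Xi_t+\eta$ then form an entrance law, which has the required properties.
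\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tip}]
We first determine when $\pi^Z$ is carried by $\cN^{\rm top}$. By~\eqref{eq:PZ} and Lemma~\ref{lem:gamma}(ii),
\[
\mathbf P^Z\big(X_0([x-1,x+1])=0\big)\le\exp\Big(-\int e^{-\lambda x}\Gamma_{g_0}\,dZ\Big).
\]
So $X_0$ is almost surely non-empty if $Z\ne0$, and almost surely unbounded above if $Z$ charges $(-\infty,-1]$. If $Z$ is carried by $[1,\infty)$, a union bound over unit intervals gives, for $x\ge0$,
\begin{equation}\label{eq:tail}
\mathbf P^Z\big(X_0((x,\infty))>0\big)\le\sum_{j\ge0}\int\Gamma_{\chi(\cdot-x-j)}\,dZ\le2e^{-x}\int\Gamma_\chi\,dZ.
\end{equation}
Thus $\pi^Z$ is carried by $\cN^{\rm top}$ if $Z$ is a non-zero measure on $[1,\infty)$, and gives it mass zero otherwise.

Let $v(\lambda)=\psi(\lambda)/\lambda$, which is strictly increasing on $[1,\infty)$. By Theorem~\ref{thm:fixed}, $\pi^{\delta_\lambda}$ is a fixed point with drift $-v(\lambda)$. Hence $\hat\pi_\lambda$ is stationary from the tip, and so is any mixture $\int\hat\pi_\lambda\,\nu(d\lambda)$. Starting from $\hat\pi_\lambda$, the family $\max X_t-v(\lambda)t$ is tight. So, starting from the mixture, $\max X_t/t$ converges in law to the image of $\nu$ under $v$. This proves that $\nu$ is unique.

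Conversely, let $\hat\pi$ be stationary from the tip. Let $X$ be given by Lemma~\ref{lem:embed}, and let $Z$ be its random measure. Almost surely, $Z$ is a non-zero measure on $[1,\infty)$. Fix such a $Z$, and let $\lambda_*$ be the minimum of its support. For $s>0$, choose $x_s\in\R$ so that
\[
Z^s(d\lambda)=e^{\lambda(x_s-sv(\lambda))}Z(d\lambda)
\]
is a probability measure. Under $\mathbf P^Z$, the configuration $X_{-s}+x_s$ has law $\pi^{Z^s}$.

Let $\lambda_*<\lambda_1<\lambda_2$. Then $x_s\le sv(\lambda_1)$ for large $s$, since otherwise the $Z^s$-mass of $[\lambda_*,(\lambda_*+\lambda_1)/2]$ would be unbounded. The density of $Z^s$ with respect to $Z$ is then at most $e^{-s(v(\lambda_2)-v(\lambda_1))}$ on $[\lambda_2,\infty)$. It follows that $Z^s\to\delta_{\lambda_*}$ weakly as $s\to\infty$, with $\int e^{k\psi}dZ^s$ bounded for each $k$. By~\eqref{eq:PZ}, $\pi^{Z^s}\to\pi^{\delta_{\lambda_*}}$, and the bound~\eqref{eq:tail} holds uniformly in large $s$. The configurations and their maxima therefore converge jointly in law. So, under $\mathbf P^Z$, the law of $\hat X_{-s}$ converges to $\hat\pi_{\lambda_*}$.

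Averaging over $Z$, and recalling that $\hat X_{-s}$ has law $\hat\pi$ for every $s$, we conclude that $\hat\pi=\int\hat\pi_\lambda\,\nu(d\lambda)$, where $\nu$ is the law of $\lambda_*$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Brownian motion and Gaussian estimates}

\begin{lemma}\label{lem:BM}
The following estimates hold.
\begin{enumerate}[(i)]
\item A one-dimensional Brownian bridge $z$ of duration $t$ from $z_0>0$ to $z_t>0$ stays positive with probability $1-e^{-2z_0z_t/t}$. Conditionally on this event, $\E\int_0^te^{-z_s}ds$ is bounded by an absolute constant.
\item A Brownian motion in $\R^d$ started from $\lambda$ avoids the closed unit ball for a time $s\in(0,1]$ with probability at most $d\,r(\lambda)/\sqrt s$.
\item If $0<\eta\le\sqrt t$ and $S=\{y:\big||y|-t\big|\le\eta\sqrt t\}$, then $\int_Sp_{t/2}(y-x)\,dy\le3d\eta$ for every $x\in\R^d$.
\end{enumerate}
\end{lemma}

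\begin{proof}
(i) The first claim is the reflection principle. The conditioned bridge is a three-dimensional Bessel bridge~\cite[Chapter~XI]{RY}, and so is the modulus of a mixture of Brownian bridges in $\R^3$. At time $s$, each of these has density at most $C(s(t-s)/t)^{-3/2}$. Hence $\E e^{-z_s}\le\min\{1,C(s\wedge(t-s))^{-3/2}\}$, and we integrate over $s$.

(ii) Let $r=r(\lambda)>0$ and $\kappa=(d-1)/2$. Until the ball is hit, the distance to it is at most $r+B_\tau+\kappa\tau$, for a one-dimensional Brownian motion $B$. This process never hits $0$ with probability $1-e^{-2\kappa r}$, and its hitting time of $0$ has density at most $r(2\pi\tau^3)^{-1/2}$. The required probability is thus at most $2\kappa r+r/\sqrt s\le dr/\sqrt s$.

(iii) On a sphere with unit normal $n$, we have $\sum_i|n_i|\ge1$, and a line parallel to a coordinate axis meets the sphere at most twice. Projecting along each axis, the surface integral of $p_{t/2}(\cdot-x)$ over any sphere is therefore at most $2d(\pi t)^{-1/2}$. Integrating over an interval of radii of length $2\eta\sqrt t$ gives $4d\eta/\sqrt\pi\le3d\eta$.
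\end{proof}

\end{document}
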